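\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Op}{\operatorname{Op}}

\title[Random waves as limits of eigenfunctions]{Berry's Random Wave as a Limit of Laplace Eigenfunctions on Generic Manifolds of Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Berry's conjecture predicts that high-frequency Laplace eigenfunctions of a negatively curved manifold look, around a typical point, like a Gaussian monochromatic wave. To our knowledge, this was not known for any sequence of eigenfunctions on any such manifold. We prove it along a subsequence for Baire-generic $C^k$ metrics, for every $k\ge2$, on every closed manifold of dimension $d>12(k+2)(k+8)$. This includes negatively curved metrics. Along the subsequence, the excursion volumes and the number of nodal domains obey the random wave predictions. In larger dimension, the same eigenfunctions can be required to have polynomially large suprema. The proof shows that a $C^k$-small perturbation produces a pointwise Weyl law in polynomially narrow spectral windows, and that a random wave from such a window is close to an exact eigenfunction of a nearby conformal metric.

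\smallskip
\noindent AMS subject classification (2020 MSC): 58J51, 58J50, 60G60, 81Q50.

\noindent Keywords: Random Waves, Berry's Conjecture, Generic Metrics, Local Weyl Law, Nodal Domains.
\end{abstract}
\maketitle
\tableofcontents

\section{Random Waves and True Eigenfunctions}

\subsection{Background and Motivations}

The geometry of random waves is studied because of a prediction of Berry \cite{Berry}: when the geodesic flow is chaotic, a Laplace eigenfunction of large frequency should resemble an isotropic Gaussian wave at the scale of its wavelength. Abert, Bergeron and Le Masson \cite{ABL} and Ingremeau \cite{Ing} turned this into a precise conjecture for negatively curved manifolds. One rescales the eigenfunction around a uniformly chosen point and asks for convergence in law.

Gass, Marinucci, Peccati, Pistolato and Stecconi \cite{GMPPS} recently brought the model closer to quantum mechanics by fixing the $L^2$ norm. They found new cancellations for the resulting \emph{uniform random waves}. Their framework requires the pointwise variance of the wave to be constant. As they observe, this is a rigid condition, which holds on homogeneous spaces and fails on hyperbolic surfaces. Behind their work lies a basic question: \emph{do the actual eigenfunctions of some chaotic manifold behave like random waves?}

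The known instances of Berry's limit change the problem in one of the following ways.
\begin{itemize}
\item[--] On round spheres and flat tori, one selects suitable functions inside large eigenspaces \cite{Bourgain,BW,NS09}. The flow is then integrable.
\item[--] On general manifolds, one superposes eigenfunctions with different eigenvalues \cite{CH,Gass}. The result is only an approximate eigenfunction.
\item[--] Ingremeau and Vogel \cite{IV} obtain Gaussian limits for Lagrangian states propagated by a randomly perturbed operator. Moy \cite{Moy} studies smoothed spectral statistics in that model.
\item[--] For eigenvectors of random regular graphs \cite{BSz}, the underlying space varies.
\end{itemize}
For a fixed negatively curved manifold, we know of no earlier result that produces even one sequence of eigenfunctions with a Gaussian local limit. See \cite{Non} for a survey of what is known about their macroscopic distribution.

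The obstacle is one of scales. In negative curvature, the pointwise Weyl law is available for frequency windows of width about $1/\log\lambda$ around $\lambda$ \cite{Berard}. To absorb the error of an approximate eigenfunction into a $C^k$-small change of the metric, one needs a window whose width is a negative power of $\lambda$. We bridge this gap when the dimension is large compared with $k$. Informally, our results are as follows.

\begin{itemize}
\item[--] A generic $C^k$ metric has a sequence of simple eigenvalues whose eigenfunctions converge to Berry's wave. See Theorem \ref{thm:A} and Corollaries \ref{cor:neg} and \ref{cor:geom}.
\item[--] This convergence is compatible with power growth of the supremum. See Theorem \ref{thm:B}.
\item[--] After a small perturbation, the constant variance condition of \cite{GMPPS} holds asymptotically in polynomially narrow windows, with no assumption on the dynamics. See Proposition \ref{p:weyl}.
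\item[--] A sufficiently accurate and non-degenerate approximate eigenfunction is close to an exact eigenfunction of a nearby conformal metric. See Proposition \ref{p:correct}.
\end{itemize}

We do not prove the full conjecture. Our statements concern a subsequence, genericity in the sense of Baire, finite smoothness and large dimension.

Several ideas have precedents. Chatterjee and Galkowski \cite{CG} turn random combinations of eigenfunctions into exact eigenfunctions by a non-local perturbation of the Laplacian. Potentials that give independent phases to different rays appear in \cite{IV}. Averaging by a complex shift of the disorder is classical in the theory of the Anderson model \cite{CFS}. Our moment recursion is in the spirit of Stein's method for concentration \cite{Cha}, and the splitting of eigenvalues follows Uhlenbeck \cite{Uhl}.

\subsection{Plan of the paper}
Section \ref{s:main} states the results and the two propositions on which they rest. These propositions are proved in Sections \ref{s:key} and \ref{s:correct}. Sections \ref{s:I} and \ref{s:II} contain the proofs of the main theorems. The Appendix proves a microlocal lemma.

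\subsection{Notations}
Throughout, $M$ is a closed connected smooth manifold of dimension $d\ge3$. For a metric $g$, we write $\Delta_g\le0$ for the Laplacian and $\mu_g$ for the volume measure normalized to have mass one. When $g$ is fixed we drop it from the notation. The norm $\|\cdot\|$ is that of $L^2(M,\vol)$, and inner products are linear in the second argument.

The parameter $h=1/\lambda$ tends to zero. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $h$, of the points of $M$ involved, and of the variables $s_c$ introduced below. The symbol $O(h^\infty)$ means $O(h^N)$ for every $N$, with the same uniformity.

\section{Assumptions, Terminology, and Main Results}\label{s:main}

\subsection{Local limits}
\emph{Berry's random wave} is the centered stationary Gaussian field $\mathsf F$ on $\R^d$ with
\[
\E\,\mathsf F(y)\mathsf F(y')=J(|y-y'|),\qquad J(|y|):=\frac1{|S^{d-1}|}\int_{S^{d-1}}e^{i\theta\cdot y}\,d\theta .
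\]
We denote by $\mathfrak B$ its law on $C^1(\R^d)$, equipped with the topology of local $C^1$ convergence.

Let $g$ be a $C^2$ metric, $\psi\in C^1(M)$ and $\lambda>0$. Sample $x$ according to $\mu_g$, sample a uniform orthonormal frame $e:\R^d\to T_xM$, and set
\[
\psi_{x,e}(y):=\psi\big(\exp_x(ey/\lambda)\big).
\]
We write $\Theta_g(\psi,\lambda)$ for the law of $(x,\psi_{x,e})$ on $M\times C^1(\R^d)$.

\begin{definition}[\bf Berry sequences]
A \emph{Berry sequence} for $g$ is a sequence of real functions $\psi_j$ such that
\[
-\Delta_g\psi_j=\lambda_j^2\psi_j,\qquad \int\psi_j^2\,d\mu_g=1,\qquad\lambda_j\to\infty,\qquad
\Theta_g(\psi_j,\lambda_j)\to\mu_g\otimes\mathfrak B\ \text{ weakly.}
\]
\end{definition}

In this language, the conjecture of \cite{ABL,Ing} predicts that in negative curvature the whole sequence of eigenfunctions has this Gaussian local limit.

\subsection{Main results, I: Berry's limit for generic metrics}
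Let $\mathcal M^k$ be the space of $C^k$ Riemannian metrics on $M$ with the $C^k$ topology. It is a Baire space.

\begin{mainthm}\label{thm:A}
Let $k\ge2$ be an integer and let $d>12(k+2)(k+8)$. Every metric in a dense $G_\delta$ subset of $\mathcal M^k$ admits a Berry sequence whose eigenvalues are simple. The same holds inside the conformal class $\{e^{2u}g_0:u\in C^k(M)\}$ of any smooth metric $g_0$.
\end{mainthm}

Since the eigenvalues are simple, no choice of basis is involved. Negative sectional curvature is a $C^2$-open condition, and closed hyperbolic manifolds exist in every dimension. We therefore obtain examples in the setting of the conjecture.

\begin{corollary}\label{cor:neg}
Under the assumptions of Theorem \ref{thm:A}, a generic negatively curved $C^k$ metric on $M$ admits a Berry sequence. In particular, for every $k$ there is a closed negatively curved manifold with a $C^k$ metric that admits one.
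\end{corollary}

Let $\nu_d>0$ be the Nazarov--Sodin constant, that is, the mean number of nodal domains of $\mathsf F$ per unit volume \cite{NS16}. Let $Z$ be a standard Gaussian variable.

\begin{corollary}\label{cor:geom}
Along the sequences of Theorem \ref{thm:A}:
\begin{enumerate}
\item[(i)] $\mu_g(\psi_j\ge u)\to\mathbb P(Z\ge u)$ for every $u\in\R$, and $\psi_j^2\mu_g\to\mu_g$ weakly;
\item[(ii)] the number of nodal domains of $\psi_j$ is $(\nu_d+o(1))\vol_g(M)\,\lambda_j^d$.
\end{enumerate}
\end{corollary}

\subsection{Main results, II: large values}
The random wave heuristic also suggests the bound $\|\psi_j\|_\infty=O(\lambda_j^\varepsilon)$, conjectured for arithmetic surfaces in \cite{IS}. It fails on certain arithmetic manifolds of higher dimension \cite{RS}. We show that it also fails for generic metrics, even along a Berry sequence.

\begin{mainthm}\label{thm:B}
For every integer $k\ge2$ and every $B>0$ there is $d_0$ such that, if $d\ge d_0$, the conclusion of Theorem \ref{thm:A} holds with the additional property $\|\psi_j\|_\infty>\lambda_j^B$.
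\end{mainthm}

\subsection{Narrow windows and exact eigenfunctions}\label{ss:two}
Fix a smooth metric $g$ and an integer $k\ge 2$. Put
\[
\delta:=\frac1{k+8}\le\frac1{10},\qquad r:=h^\delta,\qquad P_0:=-h^2\Delta-1 .
\]
Let $(y_c)$ be a maximal $r$-separated subset of $M$, and let $C_0$ be a large constant depending only on $(M,g)$. Set $W_c(y):=W(\dist(y,y_c)/r)$, where $W$ is smooth, takes values in $[0,1]$, equals $1$ on $[0,C_0]$ and vanishes on $[2C_0,\infty)$.

Let $(s_c)$ be independent random variables with a common density $\varpi\in C_c^\infty((-1,1))$ that is even and non-increasing on $[0,1]$. Define
\begin{equation}\label{e:v}
v:=h^{1-2\delta}\sum_cs_cW_c,\qquad P:=P_0+v .
\end{equation}
We have $\sum_cW_c\lesssim1$ and $|\nabla^iv|\lesssim h^{1-(2+i)\delta}$ for every $i$. In particular, $v\to0$ in $C^{k+1}$.

Call $\phi$ a \emph{window function} if it is a real Schwartz function whose Fourier transform has compact support.

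\begin{proposition}[\bf Weyl law in narrow windows]\label{p:weyl}
Let $A>2$, $\eta:=h^A$ and $d>6A(k+8)$. For every window function $\phi$ and every $R>0$,
\[
\sup_{\dist(x,x')\le Rh}\Big|\frac{h^d}{\eta}\,\phi^2(P/\eta)(x,x')-c_d\Big(\int_\R\phi^2\Big)J\big(\dist(x,x')/h\big)\Big|\longrightarrow0
\]
in probability, where $c_d:=|S^{d-1}|/(2(2\pi)^d)$.
\end{proposition}

The second ingredient is deterministic.

\begin{proposition}[\bf Exact correction]\label{p:correct}
Let $b>0$ and $A>1+2b+(k+1)(b+\frac32)$. Let $v=v_h$ be any family of smooth real functions tending to $0$ in $C^{k+1}$, and let $P=P_0+v$. Suppose that $\psi=\psi_h$ is smooth, real, and satisfies
\begin{enumerate}
\item[(a)] $h^i|\nabla^i\psi|\lesssim h^{-b}$ and $h^i|\nabla^iP\psi|\lesssim h^{A-b}$ for $0\le i\le k+1$;
\item[(b)] $\sup_xh^{-d}\vol\big(B(x,h)\cap\{|\psi|<h^{1/3}\}\big)\to0$.
\end{enumerate}
Then, for small $h$, there are smooth functions $w>0$ and $\omega$, with $w\to1$ in $C^k$ and $\omega\to0$ in $C^1$, such that
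\[
-\Delta_{g_h}\frac{\psi+\omega}{w}=h^{-2}\,\frac{\psi+\omega}{w},\qquad g_h:=w^{4/(d-2)}g .
\]
\end{proposition}

\begin{remark}
The dimension enters in one place only. The potential \eqref{e:v} gives independent phases to about $r^{-d}$ families of rays leaving a point. This gains a power of $h$ proportional to $d$, while all losses are powers of $h$ that do not depend on $d$. We have not optimized the constants.
\end{remark}

\section{The return amplitude: a key idea}\label{s:key}

In this section we prove Proposition \ref{p:weyl}. Write $f:=\phi^2$, $\hat f(\tau):=\int f(E)e^{i\tau E}dE$ and $U(t):=e^{-itP/h}$.

\subsection{Reduction to an integral over time}
Fix a real $\chi\in C_c^\infty((-\frac12,\frac12))$ equal to $1$ near $0$, and set $u_x:=\chi(P_0)\delta_x$. The operator $\chi(P_0)$ is pseudodifferential \cite[Chapter 14]{Zw}. Hence, in normal coordinates at $x$, up to a fixed cutoff in $y$ and an error $O(h^\infty)$,
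\[
u_x(y)=h^{-d}\int e^{iy\cdot\xi/h}\,b_x(\xi)\,d\xi .
\]
Here $b_x$ has bounded derivatives and is supported in $\Sigma:=\{\frac12\le|\xi|^2\le\frac32\}$.

Choose a maximal $r$-separated set $(\xi_\theta)$ in $\Sigma$. Choose a partition of unity $(\beta_\theta)$ on $\Sigma$, with $\beta_\theta$ supported in $B(\xi_\theta,2r)$ and $|\partial^\alpha\beta_\theta|\lesssim r^{-|\alpha|}$. Define $u_{x,\theta}$ by replacing $b_x$ with $b_x\beta_\theta$ above. By Plancherel's identity,
\begin{equation}\label{e:norms}
u_x=\sum_\theta u_{x,\theta}+O(h^\infty),\qquad\|u_x\|^2\lesssim h^{-d},\qquad\|u_{x,\theta}\|^2\lesssim r^dh^{-d}.
\end{equation}

Fix $t_0>0$ such that $6t_0$ is smaller than the injectivity radius. We shall also allow complex values of the $s_c$. If $\operatorname{Im}s_c\le0$ for all $c$, then $U(t)$ is a contraction for $t\ge0$. The next lemma is proved in the Appendix.

\begin{lemma}\label{l:micro}
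\begin{enumerate}
\item[(i)] For real $s_c\in[-1,1]$, we have $\|\phi(P/\eta)(\delta_x-u_x)\|=O(h^\infty)$.
\item[(ii)] Let $|s_c|\le2$ and $\operatorname{Im}s_c\le0$ for all $c$. Let $(u,K)$ be either $(u_x,\Sigma)$ or $(u_{x,\theta},\Sigma\cap\overline B(\xi_\theta,2r))$. For $0\le t\le t_0$, the $L^2$ norm of $U(t)u$ outside the $Ch^{1/4}$-neighborhood of $\{\exp_x(2t\xi):\xi\in K\}$ is $O(h^\infty)$.
\end{enumerate}
\end{lemma}

Let $\dist(x,x')\le Rh$. Define the \emph{return amplitude}
\[
F(t):=h^d\langle u_{x'},U(t)u_x\rangle ,
\]
so that $|F|\lesssim1$. By part (i) and Fourier inversion,
\begin{equation}\label{e:fourier}
\frac{h^d}\eta f(P/\eta)(x,x')=\frac1{2\pi h}\int_\R\hat f(\eta t/h)F(t)\,dt+O(h^\infty).
\end{equation}
The integrand is supported in $|t|\lesssim h^{1-A}$. Negative times reduce to positive ones by conjugating and exchanging $x$ with $x'$.

\subsection{Short times}
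Set $t_1:=h^{2/9}$. For $t_1\le t\le t_0$, the rays issued from $x$ are at distance at least $t_1\gg h^{1/4}$ from $x$. On the other hand, $u_{x'}$ is concentrated within $O(h^{1/4})$ of $x$. Lemma \ref{l:micro}(ii) therefore gives
\begin{equation}\label{e:middle}
F(t)=O(h^\infty)\qquad\text{for }t_1\le|t|\le t_0 .
\end{equation}

Take an even $\zeta\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and insert $\zeta(t/t_1)$ in \eqref{e:fourier}. Replacing $\hat f(\eta t/h)$ by $\hat f(0)$ costs $O(\eta t_1^2/h^2)=o(1)$. What remains is
\begin{equation}\label{e:short}
\Big(\int f\Big)\frac{h^d}{\sigma}\,\langle u_{x'},\zeta_1(P/\sigma)u_x\rangle,\qquad\sigma:=h/t_1=h^{7/9},
\end{equation}
where $\zeta_1$ is a Schwartz function with integral one.

Let $e_j$ be an orthonormal eigenbasis of $-\Delta$, with eigenvalues $\kappa_j^2$. H\"ormander's theorem \cite{Hor} states that
\[
\sum_{\kappa_j\le\kappa}e_j(x)e_j(x')=(2\pi)^{-d}\int_{|\xi|\le\kappa}e^{i\xi_1\dist(x,x')}d\xi+O(\kappa^{d-1}),
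\]
uniformly for $\dist(x,x')\lesssim1/\kappa$. Since $h\ll\sigma\ll1$, summation by parts gives
\begin{equation}\label{e:hor}
\frac{h^d}\sigma\langle u_{x'},\zeta_1(P_0/\sigma)u_x\rangle=c_dJ(\dist(x,x')/h)+o(1),\qquad
\|(P_0/\sigma+i)^{-1}u_x\|^2\lesssim\sigma h^{-d}.
\end{equation}

It remains to compare $P$ with $P_0$. Put $\zeta_2(E):=(1+E^2)\zeta_1(E)$, so that
\[
\langle u_{x'},\zeta_1(P/\sigma)u_x\rangle=\big\langle(P/\sigma+i)^{-1}u_{x'},\ \zeta_2(P/\sigma)(P/\sigma+i)^{-1}u_x\big\rangle .
\]
Let $\varepsilon_h:=\|v\|_\infty/\sigma\lesssim h^{2/9-2\delta}$, which tends to zero. By the resolvent identity, replacing $P$ with $P_0$ changes $(P/\sigma+i)^{-1}u_x$ by a relative error $O(\varepsilon_h)$. By Duhamel's formula, it changes $\zeta_2(P/\sigma)$ by $O(\varepsilon_h)$ in operator norm. In view of \eqref{e:hor}, the quantity \eqref{e:short} equals
\[
c_d\Big(\int f\Big)J(\dist(x,x')/h)+o(1),
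\]
uniformly in $x$, $x'$ and the disorder.

\subsection{Long times}
For $t\ge t_0$ we have no parametrix. We only use that each $u_{x,\theta}$ has already crossed one particular bump.

\begin{lemma}\label{l:moments}
For every integer $p\ge1$ and every $t$ with $t_0\le t\lesssim h^{1-A}$,
\[
\E|F(t)|^{2p}\le C_p\big(r^{d/2}h^{-A}\big)^p .
\]
\end{lemma}

\begin{proof}
Write $F=\sum_\theta F_\theta+O(h^\infty)$, where $F_\theta:=h^d\langle u_{x'},U(t)u_{x,\theta}\rangle$. By \eqref{e:norms},
\begin{equation}\label{e:Ftheta}
|F_\theta|\lesssim r^{d/2}.
\end{equation}
Choose $c(\theta)$ such that $y_{c(\theta)}$ is within distance $r$ of $\exp_x(2t_0\xi_\theta)$. The map $\xi\mapsto\exp_x(2t_0\xi)$ is bi-Lipschitz on $\Sigma$. Hence each $c$ equals $c(\theta)$ for a bounded number of $\theta$.

\smallskip
\emph{Step 1: averaging over $s_{c(\theta)}$ kills $F_\theta$.}
Let $c=c(\theta)$ and freeze the other variables at real values. Then $F_\theta$ is an entire function of $s_c$. Take $s_c=s-i\tau$, with $|s|\le1$ and $0\le\tau\le1$, and set $u(t'):=U(t')u_{x,\theta}$.

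Let $t'\in[t_0-r,t_0]$. If $C_0$ is large enough, Lemma \ref{l:micro}(ii) shows that $u(t')$ is $O(h^\infty)$ outside $B(y_c,C_0r)$, where $W_c=1$. For such $t'$,
\[
\frac{d}{dt'}\|u\|^2=-2\tau h^{-2\delta}\langle u,W_cu\rangle\le-2\tau h^{-2\delta}\|u\|^2+O(h^\infty).
\]
At all other times the norm is non-increasing. Since $rh^{-2\delta}=h^{-\delta}$, we get
\[
|F_\theta(s-i\tau)|\lesssim e^{-\tau h^{-\delta}}+O(h^\infty).
\]

Fix $N$, and extend $\varpi$ to the lower half-plane by
\[
\tilde\varpi(s-i\tau):=\zeta(2\tau)\sum_{j\le N}\varpi^{(j)}(s)\frac{(-i\tau)^j}{j!}.
\]
Then $|\bar\partial\tilde\varpi|\lesssim\tau^N$, and Stokes' formula gives
\[
\Big|\int F_\theta(s)\varpi(s)\,ds\Big|\lesssim\int_0^1\tau^Ne^{-\tau h^{-\delta}}d\tau+O(h^\infty)\lesssim h^{\delta N}.
\]
Thus the average of $F_\theta$ over the single variable $s_{c(\theta)}$ is $O(h^\infty)$.

\smallskip
\emph{Step 2: the total influence is polynomial.}
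From now on all variables are real. Duhamel's formula gives
\[
\partial_{s_c}F=-ih^{d-2\delta}\int_0^t\langle U(t'-t)u_{x'},\,W_cU(t')u_x\rangle\,dt' .
\]
Using $\sum_cW_c\lesssim1$ and the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{e:influence}
\sum_c|\partial_{s_c}F|\lesssim h^{-2\delta}t\lesssim h^{-A}.
\end{equation}

\smallskip
\emph{Step 3: the recursion.}
Let $\Phi:=F^{p-1}\bar F^p$, and let $\Phi^c$ be its value when $s_c$ is set to zero. Since $\Phi^c$ is bounded and does not depend on $s_c$, Step 1 gives $\E[F_\theta\Phi^{c(\theta)}]=O(h^\infty)$.

The monotonicity of $\varpi$ gives $\mathbb P(s_c>a)\le\varpi(a)$ for $a\ge0$. It follows that $\E|\Phi-\Phi^c|\le\E|\partial_{s_c}\Phi|$. Combining this with \eqref{e:Ftheta} and \eqref{e:influence},
\begin{align*}
\E|F|^{2p}&=\sum_\theta\E\big[F_\theta\,(\Phi-\Phi^{c(\theta)})\big]+O(h^\infty)\\
&\lesssim r^{d/2}\sum_c\E|\partial_{s_c}\Phi|+O(h^\infty)
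\ \lesssim\ r^{d/2}h^{-A}\,\E|F|^{2p-2}+O(h^\infty).
\end{align*}
The lemma follows by induction on $p$.
\end{proof}

\subsection{Proof of Proposition \ref{p:weyl}}
Let $L(x,x')$ be the contribution of $|t|\ge t_0$ to \eqref{e:fourier}. By Lemma \ref{l:moments} and Minkowski's inequality, for every $p$,
\[
\big(\E|L(x,x')|^{2p}\big)^{1/2p}\lesssim h^{-1}\cdot h^{1-A}\cdot\big(r^{d/2}h^{-A}\big)^{1/2}=h^{\epsilon},\qquad\epsilon:=\frac{\delta d}4-\frac{3A}2>0 .
\]
Hence $|L(x,x')|\le h^{\epsilon/2}$ outside an event of probability $O(h^\infty)$.

The map $x\mapsto u_x\in L^2$ is Lipschitz with constant $O(h^{-d/2-1})$. So $L$ is Lipschitz with a deterministic constant that is polynomial in $1/h$. A union bound over a net of polynomial size gives $\sup|L|\to0$ in probability. Together with \eqref{e:middle} and the evaluation of \eqref{e:short}, this proves the proposition. \qed

\section{From approximate to exact eigenfunctions}\label{s:correct}

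We now prove Proposition \ref{p:correct}. The naive correction of the potential, $-P\psi/\psi$, is singular on the nodal set. We avoid the division by inverting the operator $P+h^{-1}\psi^2$.

\subsection{A bounded inverse}

\begin{lemma}\label{l:inverse}
For small $h$, the operator $P+h^{-1}\psi^2$ has an inverse on $C(M)$ whose norm is bounded uniformly in $h$.
\end{lemma}

\begin{proof}
Let $(X_t)$ be the diffusion with generator $h^2\Delta$, and let $S:=\{|\psi|<h^{1/3}\}$. For $t\in[\frac12,1]$, the density of $X_t$ is $O(h^{-d})$. Moreover, $\dist(X_0,X_t)/h$ is tight, uniformly in $X_0$, $t$ and $h$.

By (b), we therefore have $\mathbb P_x(X_t\in S)\to0$ uniformly in $x$ and in $t\in[\frac12,1]$. By Markov's inequality, with probability $1-o(1)$ the path spends time at least $\frac14$ outside $S$. Outside $S$ we have $h^{-1}\psi^2\ge h^{-1/3}$. Hence, for small $h$,
\[
\sup_x\E_x\exp\Big(-\int_0^1h^{-1}\psi^2(X_t)\,dt\Big)\le e^{-3}.
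\]
Since $v-1\ge-2$, the Feynman--Kac formula and the Markov property give
\[
\big\|e^{-t(P+h^{-1}\psi^2)}\big\|_{C(M)\to C(M)}\le e^{2t-3\lfloor t\rfloor}.
\]
Integrating over $t\in(0,\infty)$ proves the claim.
\end{proof}

\subsection{Correcting the potential}
Consider the equation
\begin{equation}\label{e:omega}
(P+h^{-1}\psi^2)\,\omega=-P\psi-h^{-1}\psi\,\omega^2 .
\end{equation}
By (a) and Lemma \ref{l:inverse}, it is a fixed point problem on a ball of radius $Ch^{A-b}$ in $C(M)$. The Lipschitz constant on that ball is $O(h^{A-1-2b})=o(1)$. Hence there is a solution with $\|\omega\|_\infty\lesssim h^{A-b}$, and it is smooth by elliptic regularity.

Expanding the product shows that \eqref{e:omega} is equivalent to
\begin{equation}\label{e:exact}
(P+h^{-1}\psi\omega)(\psi+\omega)=0 .
\end{equation}

To bound derivatives, rescale a ball of radius $\ell:=h^{b+3/2}$ to unit size. In the new coordinates, \eqref{e:omega} reads
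\[
\Delta'\omega=h^{1+2b}\big[(v-1+h^{-1}\psi^2)\,\omega+h^{-1}\psi\,\omega^2+P\psi\big].
\]
By (a), the coefficients of $\omega$ and $\omega^2$ are bounded in $C^{k+1}$, and the source term is $O(h^{A-b})$ in $C^{k+1}$. Interior elliptic estimates give
\[
|\nabla^i\omega|\lesssim h^{A-b}\ell^{-i}\qquad\text{for }i\le k+1 .
\]
In particular $\omega\to0$ in $C^1$, and
\[
\|h^{-1}\psi\omega\|_{C^{k+1}}\lesssim h^{A-1-2b-(k+1)(b+3/2)}\to0 .
\]
With $\varphi:=\psi+\omega$ and $V:=v+h^{-1}\psi\omega$, equation \eqref{e:exact} becomes
\begin{equation}\label{e:schr}
-h^2\Delta\varphi=(1-V)\varphi,\qquad V\to0\ \text{ in }C^{k+1}.
\end{equation}

\subsection{Absorbing the potential into the metric}
Let $\alpha:=4/(d-2)$. For $g_h=w^\alpha g$ one has the identity
\[
\Delta_{g_h}(\varphi/w)=w^{-1-\alpha}\big(\Delta\varphi-\varphi\,\Delta w/w\big).
\]
By \eqref{e:schr}, the function $\varphi/w$ is thus an eigenfunction of $g_h$ with eigenvalue $h^{-2}$ as soon as
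\[
-h^2\Delta w+w^{1+\alpha}=(1-V)w .
\]
Setting $w=1+z$, this becomes
\[
z=-(\alpha-h^2\Delta)^{-1}\Big[V(1+z)+(1+z)^{1+\alpha}-1-(1+\alpha)z\Big].
\]

Fix $q\in(d,\infty)$. The Sobolev space $W^{k+1,q}(M)$ is a Banach algebra that embeds in $C^k(M)$. The operator $(\alpha-h^2\Delta)^{-1}$ has norm at most $1/\alpha$ on $L^q$ and commutes with $(1-\Delta)^{(k+1)/2}$. It is therefore bounded on $W^{k+1,q}$ uniformly in $h$.

The terms in brackets that do not involve $V$ vanish to second order at $z=0$. The contraction principle gives a solution with $\|z\|_{W^{k+1,q}}\lesssim\|V\|_{C^{k+1}}\to0$, and it is smooth by elliptic regularity. This proves Proposition \ref{p:correct}. \qed

\section{Main Result I: Proofs}\label{s:I}

\subsection{A random wave in a narrow window}\label{ss:wave}
Fix a smooth metric $g$. Let $A>2$, $\eta=h^A$ and $d>6A(k+8)$. Fix a non-zero window function $\phi$. The functions $\phi_j(E):=E^j\phi(E)$ are also window functions.

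By Proposition \ref{p:weyl} and a diagonal argument, we may choose one realization $v=v_h$ of \eqref{e:v} for each $h$, so that the conclusion of that proposition holds for all the $\phi_j$ and all $R$. From now on $v$ is deterministic.

Let $\gamma$ be Gaussian white noise on $M$, and define the smooth Gaussian field
\begin{equation}\label{e:psi}
\psi:=a_h\,\phi(P/\eta)\gamma,\qquad a_h^2:=\frac{h^d}{c_d\,\eta\int\phi^2}\to0 .
\end{equation}
After normalization, $\psi$ is a smoothly weighted version of the uniform random waves of \cite{GMPPS}. By our choice of $v$, uniformly for $\dist(x,x')\le Rh$,
\begin{equation}\label{e:cov}
\E\,\psi(x)\psi(x')=J(\dist(x,x')/h)+o(1),\qquad\E\,|P^j\psi(x)|^2\lesssim\eta^{2j}.
\end{equation}

\begin{lemma}\label{l:wave}
One can choose a realization of $\psi$ for each $h$ such that conditions (a), with $b=\frac14$, and (b) of Proposition \ref{p:correct} hold, and such that
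\[
\int\psi^2d\mu_g\to1,\qquad\Theta_g(\psi,1/h)\to\mu_g\otimes\mathfrak B .
\]
\end{lemma}

\begin{proof}
We show that each property holds in probability. A diagonal argument then selects the realizations.

\smallskip
\emph{Condition (a).} Interior elliptic estimates at scale $h$ give $j_0=j_0(d,k)$ such that, for smooth $z$ and $i\le k+1$,
\begin{equation}\label{e:elliptic}
\sup_{B(x,h)}h^i|\nabla^iz|\lesssim\sum_{j\le j_0}\Big(h^{-d}\int_{B(x,2h)}|P^jz|^2\Big)^{1/2}.
\end{equation}
Take $z=\psi$ or $z=\eta^{-1}P\psi$. By \eqref{e:cov} and Gaussianity, all moments of the right-hand side are bounded. A union bound over $O(h^{-d})$ balls gives (a) with probability $1-O(h^\infty)$.

\smallskip
\emph{Condition (b).} Fix $\beta>0$ and set $m:=3d+3$. The function
\[
(y_1,\dots,y_m)\mapsto\det\big(J(|y_i-y_j|)\big)_{i,j}
\]
is real-analytic. It is not identically zero, because $J$ vanishes at infinity. So it is positive almost everywhere. Let $\mathbb B$ be the ball of radius $2$ in $\R^d$. There is $c>0$ such that the set $\mathcal G\subset\mathbb B^m$ on which the determinant is at least $c$ has a complement of measure at most $\beta^m/2$.

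Fix a point $x$ and a frame, and let $S_x:=\{y\in\mathbb B:|\psi(\exp_x(hy))|<h^{1/3}\}$. If $|S_x|\ge\beta$, then $|S_x^m\cap\mathcal G|\ge\beta^m/2$. On the other hand, by \eqref{e:cov}, the values of $\psi$ at an $m$-tuple in $\mathcal G$ have a uniformly bounded joint density. Hence
\[
\E|S_x^m\cap\mathcal G|\lesssim h^{m/3}=h^{d+1}.
\]
It follows that $\mathbb P(|S_x|\ge\beta)\lesssim h^{d+1}$. A union bound over an $h$-net of $M$ proves (b).

\smallskip
\emph{The local limit.} Fix $G\in C(M)$, points $y_1,\dots,y_n\in\R^d$ and real numbers $t_1,\dots,t_n$. Let
\[
T(\psi):=\int G(x)\exp\Big(i\sum_jt_j\,\psi_{x,e}(y_j)\Big),
\]
where the integral is over the random frame $(x,e)$ and $\lambda=1/h$. By \eqref{e:cov}, $\E\,T(\psi)$ converges to the corresponding expectation under $\mu_g\otimes\mathfrak B$.

By Liouville's theorem, each point $\exp_x(hey_j)$ has law $\mu_g$. So $T$ is a Lipschitz function of $\psi\in L^2$, uniformly in $h$. The map $\gamma\mapsto\psi$ has operator norm $O(a_h)$. The Gaussian Poincar\'e inequality therefore gives $\operatorname{Var}T(\psi)\lesssim a_h^2\to0$. The same argument shows that $\int\psi^2d\mu_g\to1$ in probability.

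Apply this to a countable dense family of $G$, $y_j$ and $t_j$. It remains to check tightness. We have $-h^2\Delta\psi=(1-v)\psi+P\psi$, and $P\psi\to0$ uniformly. Hence
\[
\|\psi_{x,e}\|_{C^{1,1/2}(B_R)}\le C_R\big(1+\|\psi_{x,e}\|_{L^2(B_{R+1})}\big).
\]
The right-hand side is bounded in mean square over $(x,e)$. This gives tightness in $C^1(\R^d)$ and identifies the limit.
\end{proof}

\subsection{Making the eigenvalue simple}

\begin{lemma}\label{l:split}
Let $g$ be smooth, and let $\psi$ be a real eigenfunction with eigenvalue $E>0$. There are smooth conformal metrics converging to $g$ in $C^k$, with simple eigenvalues converging to $E$ and eigenfunctions converging to $\psi$ in $C^1$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the eigenspace of $E$. Suppose that $\varphi\in\mathcal E$ vanishes on the nodal set of $\psi$. On a nodal domain of $\psi$, both functions are Dirichlet ground states, so they are proportional there. By unique continuation, $\varphi\in\R\psi$.

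Since $\mathcal E$ is finite-dimensional, there are finitely many zeros $x_1,\dots,x_n$ of $\psi$ such that the quadratic form $\sum_i\varphi(x_i)^2$ on $\mathcal E$ has kernel exactly $\R\psi$. Take a smooth function $G$ approximating $\sum_i\delta_{x_i}$. The form $\int G\varphi^2$ on $\mathcal E$ then has a simple lowest eigenvalue, with an eigenvector $\psi'$ as close to $\psi$ as we wish.

Along the family $e^{2tu}g$, the first-order splitting of $E$ is governed by the form
\[
\int u\big((d-2)|\nabla\varphi|^2-dE\varphi^2\big)=\int\Big(\frac{d-2}2\Delta u-2Eu\Big)\varphi^2,\qquad\varphi\in\mathcal E .
\]
The operator $\frac{d-2}2\Delta-2E$ is invertible, so we can choose $u$ to make this form equal to $\int G\varphi^2$. By analytic perturbation theory \cite[Chapter VII]{Kato}, for small $t\ne0$ there is a simple eigenvalue whose eigenfunction tends to $\psi'$ as $t\to0$. By elliptic regularity, the convergence holds in $C^1$.
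\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
Let $\mathfrak d$ be a distance that metrizes weak convergence of probability measures on $M\times C^1(\R^d)$. Let $\mathcal O_j$ be the set of $g\in\mathcal M^k$ that have a simple eigenvalue $\lambda^2>j$ with a normalized eigenfunction $\psi$ satisfying
\[
\mathfrak d\big(\Theta_g(\psi,\lambda),\,\mu_g\otimes\mathfrak B\big)<1/j .
\]

\emph{The set $\mathcal O_j$ is open.} Under $C^2$ convergence of metrics, a simple eigenvalue converges, and its eigenfunction converges in $C^1$ for a suitable choice of sign. The exponential maps converge locally in $C^1$. Hence $\Theta_g(\psi,\lambda)$ depends continuously on $g$.

\emph{The set $\mathcal O_j$ is dense.} Smooth metrics are dense, so let $g$ be smooth. Take $A=2k+4$ and $b=\frac14$. Then
\[
6A(k+8)=12(k+2)(k+8)<d,\qquad 1+2b+(k+1)\big(b+\tfrac32\big)=\frac{7k+13}4<A .
\]
Lemma \ref{l:wave} and Proposition \ref{p:correct} give smooth conformal metrics $g_h\to g$ in $C^k$, with eigenfunctions $(\psi+\omega)/w$ of frequency $1/h$.

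We have $\omega\to0$ in $C^1$ and $w\to1$ in $C^2$. At scale $h$, the change between the normal coordinates of $g_h$ and those of $g$ tends to the identity in $C^1_{\rm loc}$, uniformly in the base point. So, after normalization, these eigenfunctions have the same limit $\mu_g\otimes\mathfrak B$ as $\psi$. Fix a small $h$ and apply Lemma \ref{l:split} to $g_h$. This produces elements of $\mathcal O_j$ arbitrarily close to $g$.

By Baire's theorem, $\bigcap_j\mathcal O_j$ is a dense $G_\delta$. Each of its elements admits a Berry sequence with simple eigenvalues. All our perturbations were conformal, so the same proof works inside a conformal class. \qed

\subsection{Proof of Corollary \ref{cor:geom}}
The pair $(x,\psi_j(x))$ converges in law to $\mu_g\otimes\mathcal N(0,1)$, which gives the first claim of (i). The second moments of $\psi_j(x)$ equal that of the limit. Hence $\psi_j^2$ is uniformly integrable, and the second claim follows.

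For (ii), let $D_j(x)$ be the nodal domain of $\psi_j$ containing $x$. Let $D(y)$ be the nodal domain of $\mathsf F$ containing $y$. The number $N_j$ of nodal domains of $\psi_j$ satisfies
\begin{equation}\label{e:count}
\frac{N_j}{\lambda_j^d\vol(M)}=\int_{\{\psi_j\neq0\}}\frac{d\mu_g(x)}{\lambda_j^d\vol(D_j(x))}.
\end{equation}
By the Faber--Krahn inequality, the integrand is uniformly bounded.

Each nodal domain of $\mathsf F$ that meets the boundary of $Q_R:=[-R,R]^d$ contains a critical point of the restriction of $\mathsf F$ to a boundary face of some dimension. By the Kac--Rice formula, the expected number of such domains is $O(R^{d-1})$. Each domain contributes at most $1$ to $\int_{Q_R}dy/|D(y)|$, and a domain contained in $Q_R$ contributes exactly $1$. Divide by $|Q_R|$, let $R\to\infty$ and use stationarity. We obtain
\[
\nu_d=\E\frac1{|D(0)|},\qquad\E\frac{\mathbf 1\{D(0)\text{ is unbounded}\}}{|D(0)|}=0 .
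\]
In particular, if $D(0)$ is unbounded then almost surely it has infinite volume.

By Skorokhod's theorem, we may couple the random frames so that the rescaled eigenfunctions converge to $\mathsf F$ almost surely. Every compact connected subset of $D(0)$ containing $0$ eventually lies in the rescaled domain $D_j(x)$. Hence
\[
\liminf_j\lambda_j^d\vol(D_j(x))\ge|D(0)| .
\]
Almost surely, $0$ is a regular value of $\mathsf F$. So, if $D(0)$ is bounded, $\mathsf F$ has the opposite sign just outside it, and the volumes converge. In both cases the integrand of \eqref{e:count} converges to $1/|D(0)|$. Bounded convergence concludes the proof. \qed

\section{Main Result II: Proof}\label{s:II}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $b:=B+1$, choose $A>1+2b+(k+1)(b+\frac32)$, and assume $d>6A(k+8)$. Keep the notation of Section \ref{ss:wave}. Fix $x_0\in M$, and add to the field \eqref{e:psi} the deterministic function
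\[
\psi^\sharp:=h^{-B-1/2}\,\frac{h^d}\eta\,\phi^2(P/\eta)\delta_{x_0}.
\]
We have
\[
P^j\psi^\sharp(x)=h^{-B-1/2}\,h^d\eta^{j-1}\big\langle\phi_j(P/\eta)\delta_x,\ \phi(P/\eta)\delta_{x_0}\big\rangle .
\]
Proposition \ref{p:weyl} and the Cauchy--Schwarz inequality give
\[
|P^j\psi^\sharp|\lesssim\eta^jh^{-B-1/2},\qquad\psi^\sharp(x_0)\gtrsim h^{-B-1/2},\qquad\|\psi^\sharp\|^2\lesssim h^{d-A-2B-1}\to0 .
\]

We check that the proof of Lemma \ref{l:wave} applies to $\psi+\psi^\sharp$.
\begin{itemize}
\item[--] Condition (a) holds with the new value of $b$, by \eqref{e:elliptic}.
\item[--] The proof of (b) only uses upper bounds on Gaussian densities, which are unaffected by a deterministic shift.
\item[--] The local limit is unchanged, because $\psi^\sharp\to0$ in $L^2$ and $P\psi^\sharp\to0$ uniformly.
\end{itemize}
Since $|\psi|\lesssim h^{-1/4}$, the eigenfunction given by Proposition \ref{p:correct} exceeds $h^{-B}$ at $x_0$ after normalization, once $h$ is small.

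The inequality $\|\psi\|_\infty>\lambda^B$ is an open condition, and it is preserved by Lemma \ref{l:split}. We may therefore add it to the definition of $\mathcal O_j$ and conclude as for Theorem \ref{thm:A}.
\end{proof}

\section{Appendix: Proof of Lemma \ref{l:micro}}

We use the semiclassical calculus in the classes $S_\varrho$, $\varrho<\frac12$, in which each derivative of a symbol may cost a factor $h^{-\varrho}$. See \cite[Chapter 4]{Zw}, and \cite[Section 3]{DG} for manifolds. By \eqref{e:v}, the function $h^{2\delta-1}v$ is bounded in $S_\delta\subset S_{1/4}$, uniformly for $|s_c|\le2$.

\subsection{Proof of (i)}
Since $v=o(1)$, the operator $P$ is elliptic on the microsupport of $1-\chi(P_0)$. For every $N$, the elliptic parametrix gives
\[
1-\chi(P_0)=P^NQ_N+R_N ,
\]
where $Q_N$ is uniformly bounded of order $-2N$, and $R_N$ has a kernel that is $O(h^\infty)$ in $C^\infty$. If $N>d$, then $\|Q_N\delta_x\|\lesssim h^{-d/2}$. The spectral theorem gives $\|\phi(P/\eta)P^N\|\lesssim\eta^N$. Since $N$ is arbitrary, the claim follows.

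\subsection{Proof of (ii)}
Let $\Gamma_t$ be the Hamiltonian flow of $|\xi|^2-1$. Fix $N$, and choose $a_0,\dots,a_N\in S_{1/4}$ with the following properties:
\begin{itemize}
\item[--] they are supported in the $h^{1/4}$-neighborhood of $\{x\}\times K$;
\item[--] $a_0=1$ on the $\frac12h^{1/4}$-neighborhood of $\{x\}\times K$;
\item[--] $a_j=1$ on a neighborhood of the support of $a_{j-1}$.
\end{itemize}
Non-stationary phase gives $(1-\Op(a_j))u=O(h^\infty)$. Set
\[
A_j(t):=\Op(a_j\circ\Gamma_{-t}),\qquad u(t):=U(t)u,\qquad z_j(t):=(1-A_j(t))u(t).
\]
Then
\[
\Big(\partial_t+\frac ihP\Big)z_j=-R_j(t)u(t),\qquad R_j:=\partial_tA_j+\frac ih[P_0,A_j]+\frac ih[v,A_j].
\]

The principal terms of the first two summands of $R_j$ cancel, which leaves an operator of norm $O(h^{1/2})$. The third summand has norm $O(h^{-1}\cdot h^{1-2\delta}\cdot h^{1/2})$. As $\delta\le\frac1{10}$, we get $\|R_j\|\lesssim h^{1/4}$.

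Moreover, $R_j$ is microsupported where $a_j\circ\Gamma_{-t}$ is not locally constant. Hence $R_jA_{j-1}=O(h^\infty)$, and so $R_ju(t)=R_jz_{j-1}(t)+O(h^\infty)$. Since $U(t)$ is a contraction, Duhamel's formula gives
\[
\sup_{0\le t\le t_0}\|z_j(t)\|\lesssim h^{1/4}\sup_{0\le t\le t_0}\|z_{j-1}(t)\|+O(h^\infty).
\]
By iteration, $u(t)=A_N(t)u(t)+O(h^{N/4-d/2})$.

The support of $a_N\circ\Gamma_{-t}$ projects into the $Ch^{1/4}$-neighborhood of $\{\exp_x(2t\xi):\xi\in K\}$, with $C$ independent of $N$. Since $N$ is arbitrary, this proves (ii). \qed

\end{document}
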